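# A sharp Rayleigh-type inequality for all matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two elements of a random basis of a matroid can be positively correlated. Huh, Schröter and Wang bounded their odds ratio by 2, and this constant is optimal for Lorentzian polynomials. We prove a new sharp inequality, valid for every weighted matroid, which lowers the constant to $(3+2\sqrt2)/4<1.458$ in general and to less than $1.1965$ for binary matroids. It follows that the correlation constant of a field depends on the field. If one of the two elements is free, the optimal constant is exactly $4/3$. The constant $1.1965$ also holds on every weighted graph for random forests and for the random-cluster model with cluster weight at most one. In these two models we prove negative correlation for a class of pairs of adjacent edges.

## 1. Introduction

Let $M$ be a matroid whose elements have positive weights $w_j$, and put $w(S)=\prod_{j\in S}w_j$. For distinct elements $e,f$, let
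$$M_{ef},\qquad M_e^f,\qquad M_f^e,\qquad M^{ef}$$
be the total weights of the sets $S$ avoiding $e$ and $f$ for which, respectively, $S+e+f$, $S+e$, $S+f$ and $S$ is a basis. We study the inequality
$$M_{ef}\,M^{ef}\le C\,M_e^f\,M_f^e. \tag{1}$$
For $C\ge1$ it implies $\Pr(e,f\in B)\le C\Pr(e\in B)\Pr(f\in B)$, where the basis $B$ is chosen with probability proportional to $w(B)$.

For graphs, (1) with $C=1$ is Rayleigh's monotonicity law. Choe and Wagner [2], following Feder and Mihail [4], studied the matroids that obey this law. Not all do: the binary matroid $S_8$ of Seymour and Welsh [11] does not. We ask what replaces Rayleigh's law in an arbitrary matroid.

Following Huh, Schröter and Wang [9], let $\alpha_{\rm Mat}$ be the least $C$ for which (1) always holds. Define the *correlation constant* $\alpha(\mathbb F)$ of a field in the same way, using only $\mathbb F$-representable matroids.

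### Previous results

- Huh, Schröter and Wang [9] proved $8/7\le\alpha(\mathbb F)\le\alpha_{\rm Mat}\le2$, the upper bound by Hodge theory. They asked for the values of these constants and whether $\alpha(\mathbb F)$ depends on $\mathbb F$. They conjectured that $\alpha(\mathbb F_2)=8/7$.
- Brändén and Huh [1] extended the bound 2 to Lorentzian polynomials, for which it is optimal. Their result covers independent sets and the random-cluster model with cluster weight at most one.
- Divoux and Wang raised the lower bound for general matroids to $4/3$ (see [14, §1.5]). To our knowledge, no upper bound below 2 was known for $\alpha_{\rm Mat}$ or for any $\alpha(\mathbb F)$.
- For forests of graphs and for the random-cluster model, the conjectured constant is 1 (Kahn [10], Grimmett–Winkler [6]). The recent paper [14] proves $\Pr(e,f)\le\frac43\Pr(e)\Pr(f)$ for uniform forests. For the random-cluster model, Tang and Zhang [13] obtain parameter-dependent bounds whose supremum is 2.

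### New results

Let $M$ have rank $r$ and ground set $E\sqcup X$, where $M|X$ is simple of rank two. Thus $X$ is a set of at least two distinct points on a line. Elements of $E$ may also lie on this line. Only the elements of $E$ carry weights. Define
$$\begin{aligned}
\mathcal A&=\{A\subseteq E: |A|=r-2,\ A\cup X\text{ spans }M\},\\
\mathcal S&=\{S\subseteq E: |S|=r-1,\ S\text{ is independent},\ S\cup X\text{ spans }M\},\\
\mathcal B&=\{B\subseteq E: B\text{ is a basis of }M\}.
\end{aligned}$$
The closure of a set $S\in\mathcal S$ contains at most one point of $X$. We say that $S$ has *type* $x$ if its closure contains $x\in X$, and *type* $*$ if it contains no point of $X$. Let $p_x$ and $p_*$ be the total weights of the sets of these types. Let $c$ and $d$ be the total weights of $\mathcal A$ and $\mathcal B$.

**Theorem 1.** *If $s=\sqrt{cd}$ is positive, then*
$$\sum_{x\in X}\frac{p_x}{s+p_x}+\frac{p_*}{s}\ \ge\ 1. \tag{2}$$

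Section 5 gives, over every field, infinitely many families that attain equality in the limit.

Below, $q$ is a prime power or $\infty$, with $1/\infty=0$. Let $\mathcal M_q$ be the class of $\mathbb F_q$-representable matroids, and let $\mathcal M_\infty$ be the class of all matroids. Put
$$\theta=\sqrt2-1,\qquad C_q=\Big(2\theta+\frac{\theta^2}{q}\Big)^{-2}.$$

**Theorem 2.** *The least constant $C$ for which (1) holds throughout $\mathcal M_q$ lies between $4q/(3q+1)$ and $C_q$. In particular,*
$$\alpha_{\rm Mat}\le\frac{3+2\sqrt2}{4},\qquad \alpha(\mathbb F_2)\le\frac{36+16\sqrt2}{49}.$$
*Moreover, $\alpha(\mathbb F_2)<\alpha(\mathbb F_3)<\alpha(\mathbb F)$ for every infinite field $\mathbb F$.*

| Class | Lower bound | Upper bound (previously 2) |
|---|---|---|
| binary | $8/7=1.142\ldots$ [9] | $1.1965$ |
| ternary | $6/5$ | $1.2750$ |
| $\mathbb F_4$-representable | $16/13=1.230\ldots$ | $1.3172$ |
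| all matroids | $4/3$ (Divoux–Wang) | $1.4572$ |

Under an additional hypothesis we find the exact constant. Let $g$ be the total weight of the sets $S$ avoiding $e,f$ for which both $S+e$ and $S+f$ are bases.

**Theorem 3.** *If $M\in\mathcal M_q$ and $g\ge(1-1/q)M_e^f$, then (1) holds with $C=4q/(3q+1)$, and this constant is optimal. In particular, among all matroids in which $f$ is free (lies in no nonspanning circuit), the optimal constant is $4/3$.*

Next consider measures $\mu(S)\propto w(S)\chi(S)$ on subsets of the ground set, where $\chi$ is one of the following:

- the indicator of the independent sets;
- the indicator of the spanning sets;
- the random-cluster weight $\chi(S)=\lambda^{r-\operatorname{rk}S}$, with $0<\lambda\le1$.

**Theorem 4.** *For $M\in\mathcal M_q$, each of these measures satisfies*
$$\mu(e,f\in S)\,\mu(e,f\notin S)\le C_q\,\mu(e\in S,f\notin S)\,\mu(f\in S,e\notin S)$$
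*for all distinct $e,f$. Hence, on every finite weighted graph, random forests and the random-cluster model with $\lambda\le1$ satisfy*
$$\mu(e,f\in S)\le1.1965\,\mu(e\in S)\,\mu(f\in S).$$
*So do random connected spanning subgraphs of a connected graph.*

Write $v\leftrightarrow v'$ for the event that two vertices are connected in $S$.

**Theorem 5.** *Let $\mu$ be the forest measure, or a random-cluster measure with $0<\lambda\le1$, on a finite weighted graph. Let $e=v_0v_1$ and $f=v_0v_2$ be edges, with $v_0,v_1,v_2$ distinct. If*
$$\mu(v_1\leftrightarrow v_2)\ge\max\{\mu(v_0\leftrightarrow v_1),\ \mu(v_0\leftrightarrow v_2)\},$$
*then $\mu(e,f\in S)\le\mu(e\in S)\,\mu(f\in S)$.*

The hypothesis holds whenever a weight-preserving automorphism permutes $v_0,v_1,v_2$ cyclically. So, at every constant edge weight, Theorem 5 applies to adjacent edges of $K_n$ and to two sides of a face of the $n\times n$ triangular torus. On $K_n$, negative correlation of all pairs is known for uniform forests [7] and for the random-cluster model with constant edge weight at least 1 [3].

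We do not determine $\alpha_{\rm Mat}$ or $\alpha(\mathbb F_2)$ exactly, and we do not prove the forest conjecture.

### Method

We treat $\mathcal S\cup\mathcal B$ as an electrical network and sum a quadratic expression in its currents in two ways. Grouped by rank-two contractions, the sum is bounded below by a trace inequality. Grouped by bases, it is bounded above using the parallel classes of a rank-two *dual* minor.

Reduction to rank two is in the spirit of Garland's method [5] and the Bochner method [12]. Studying correlations through a Poisson equation goes back to Helffer and Sjöstrand [8], and a Bochner-type covariance identity underlies the forest bound in [14]. Our proofs use only elementary matroid theory and linear algebra.

## 2. A trace inequality

**Lemma 6.** *Let a nonempty finite set $V$ be partitioned into blocks, and attach a real number $Y_K$ to each block $K$. Let $w_j>0$, $h_j\in\mathbb R$ and $u_{jk}=u_{kj}\in\mathbb R$. Define*
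$$\Phi_{jk}=\begin{cases}w_k(u_{jk}+h_j)&\text{if $j,k$ lie in different blocks},\\0&\text{otherwise}.\end{cases}$$
*Suppose that $\sum_k\Phi_{jk}=1-Y_K$ whenever $j\in K$. Then*
$$\operatorname{tr}\Phi^2\ge1-\sum_KY_K^2.$$

*Proof.* For each block $K$, choose $\ell_K$ so that $\sum_{k\in K}w_k(\ell_K-h_k)=Y_K$. Define a symmetric matrix $U$ by $U_{jk}=\ell_K$ if $j,k\in K$, and $U_{jk}=u_{jk}+h_j+h_k$ if $j,k$ lie in different blocks. Put
$$\Psi_{jk}=w_k(U_{jk}-h_k).$$
Outside the diagonal blocks, $\Psi$ agrees with $\Phi$. The diagonal block indexed by $K$ has identical rows, each with sum $Y_K$. Therefore
$$\Psi\mathbf 1=\mathbf 1,\qquad \operatorname{tr}\Psi^2=\operatorname{tr}\Phi^2+\sum_KY_K^2.$$

Give $\mathbb R^V$ the inner product $\langle a,b\rangle=\sum_jw_ja_jb_j$. If $a,b\perp\mathbf 1$, then
$$\langle a,\Psi b\rangle=\sum_{j,k}w_jw_ka_jb_kU_{jk},$$
which is symmetric in $a$ and $b$. So, in an orthonormal basis beginning with a multiple of $\mathbf 1$,
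$$\Psi=\begin{pmatrix}1&*\\0&H\end{pmatrix}$$
with $H$ real and symmetric. Hence $\operatorname{tr}\Psi^2=1+\operatorname{tr}H^2\ge1$. ∎

## 3. Proof of Theorem 1

Let $\Gamma$ be the bipartite graph on $\mathcal S\sqcup\mathcal B$ in which $S$ is joined to $B$ when $S\subset B$. Since $d>0$, the set $E$ spans $M$.

### Step 1. We may assume that $\Gamma$ is connected

Extend $M$ freely by an element $\omega$ of weight $\varepsilon$, and add $\omega$ to $E$. The numbers $c,d,p_x,p_*$ tend to their original values as $\varepsilon\to0$. So it suffices to prove (2) for the extension. We show that its graph $\Gamma$ is connected.

Fix $e\in X$, and let $\mathcal K\subseteq\mathcal S$ consist of the sets $I\subseteq E-\omega$ such that $I+e$ is a basis. These are the bases of $(M/e)|(E-\omega)$. If $I,I'\in\mathcal K$ differ by one exchange, then
$$I,\quad I+\omega,\quad (I\cap I')+\omega,\quad I'+\omega,\quad I'$$
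is a path in $\Gamma$. Thus $\mathcal K$ lies in one component.

Let $B\in\mathcal B$. If $\omega\notin B$, then $B$ contains a member of $\mathcal K$, because $e$ is not a loop. Otherwise write $B=I+\omega$. If $I\in\mathcal K$, then again $B$ has a neighbour in $\mathcal K$. If not, then $e\in\operatorname{cl}I$. Choose $j\in I$ such that $I-j+e$ is independent, and extend $I-j$ to some $I'\in\mathcal K$. Then
$$B,\quad I-j+\omega,\quad I'+\omega,\quad I'$$
is a path in $\Gamma$.

Finally, every member of $\mathcal S$ lies in a member of $\mathcal B$. So $\Gamma$ is connected.

### Step 2. An electrical flow

Fix real numbers $Y_x$ for $x\in X$, and put $Y_*=0$. For $S\in\mathcal S$, let $\xi(S)=1-Y_{\operatorname{type}(S)}$. Define
$$R=\frac1d\sum_{S\in\mathcal S}w(S)\xi(S)=\frac1d\Big(p_*+\sum_{x\in X}(1-Y_x)p_x\Big).$$

Give each edge $SB$ of $\Gamma$ the conductance $w(B)$. Inject current $w(S)\xi(S)$ at each $S$, and extract current $w(B)R$ at each $B$. The totals agree and $\Gamma$ is connected, so Kirchhoff's equations have a solution.

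Write $h(S)$ for the potential at $S$ and $-u(B)$ for the potential at $B$. Then $\psi(S,B)=u(B)+h(S)$ satisfies
$$\sum_{k:\,S+k\in\mathcal B}w_k\,\psi(S,S+k)=\xi(S)\qquad(S\in\mathcal S), \tag{3}$$
$$\sum_{j:\,B-j\in\mathcal S}\psi(B-j,B)=R\qquad(B\in\mathcal B). \tag{4}$$
The values of $\psi$ may have either sign. We shall estimate
$$Q=\sum_{(A,j,k)}w(A+j+k)\,\psi(A+j,\,A+j+k)\,\psi(A+k,\,A+j+k),$$
where the sum is over ordered triples with $A\in\mathcal A$ and $A+j+k\in\mathcal B$.

### Step 3. Grouping by $A$

Fix $A\in\mathcal A$. The matroid $M/A$ has rank two, and in it the points of $X$ are pairwise nonparallel nonloops. Let $V$ be the set of nonloops of $M/A$ that lie in $E$, partitioned into parallel classes. It is nonempty because $E$ spans $M$.

For $j\in V$, the set $A+j$ belongs to $\mathcal S$. It has type $x$ exactly when $j$ is parallel to $x$ in $M/A$. So the type is constant on each class, and each $x\in X$ is the type of at most one class. Also, $A+j+k\in\mathcal B$ exactly when $j,k\in V$ lie in different classes.

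For such pairs put $\Phi_{jk}=w_k\psi(A+j,A+j+k)$, and put $\Phi_{jk}=0$ for the other pairs. By (3), Lemma 6 applies with $u_{jk}=u(A+j+k)$ and $h_j=h(A+j)$. It gives
$$\operatorname{tr}\Phi^2\ge1-\sum_{x\in X}Y_x^2.$$
The contribution of $A$ to $Q$ is $w(A)\operatorname{tr}\Phi^2$. Hence
$$Q\ge c\Big(1-\sum_{x\in X}Y_x^2\Big). \tag{5}$$

### Step 4. Grouping by $B$

Fix $B\in\mathcal B$. The matroid $(M/X)|B$ has $r$ elements and rank $r-2$, so its dual $N$ has rank two. By the definitions:

- $B-j\in\mathcal S$ if and only if $j$ is a nonloop of $N$;
- $B-j-k\in\mathcal A$ if and only if $\{j,k\}$ is a basis of $N$.

For $x\in X$, let $J_x$ be the set of nonloops $j$ of $N$ for which $B-j$ has type $x$. We claim that $J_x$, if nonempty, is a parallel class of $N$. Take $j\in J_x$ and another nonloop $k$.

If $k\in J_x$, then the fundamental circuit of $x$ with respect to $B$ avoids $j$ and $k$. So $x\in\operatorname{cl}(B-j-k)$, and $(B-j-k)\cup X$ has rank at most $r-1$. Thus $j$ and $k$ are parallel in $N$.

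If $k\notin J_x$, then $x\notin\operatorname{cl}(B-j-k)$, so $\operatorname{cl}(B-j-k+x)=\operatorname{cl}(B-j)$. Hence $(B-j-k)\cup X$ spans $M$, and $j$ and $k$ are not parallel. This proves the claim.

Put $z_x(B)=\sum_{j\in J_x}\psi(B-j,B)$. By (4), the contribution of $B$ to $Q$ is
$$w(B)\Big[R^2-\sum_K\Big(\sum_{j\in K}\psi(B-j,B)\Big)^2\Big]\le w(B)\Big[R^2-\sum_{x\in X}z_x(B)^2\Big],$$
where $K$ runs over the parallel classes of $N$.

By (3), $\sum_Bw(B)z_x(B)=(1-Y_x)p_x$. The Cauchy–Schwarz inequality therefore gives
$$Q\le dR^2-\frac1d\sum_{x\in X}(1-Y_x)^2p_x^2. \tag{6}$$

### Step 5. Choosing the numbers $Y_x$

Combining (5) and (6), we obtain, for all real $Y_x$,
$$s^2\Big(1-\sum_xY_x^2\Big)\le\Big(p_*+\sum_x(1-Y_x)p_x\Big)^2-\sum_x(1-Y_x)^2p_x^2. \tag{7}$$
Take $Y_x=p_x/(s+p_x)$, so that $(1-Y_x)p_x=sY_x$. The sums of squares cancel, leaving
$$s^2\le\Big(p_*+s\sum_xY_x\Big)^2.$$
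Taking square roots gives (2). ∎

*Remark.* Suppose that $X=\{e,f\}$ and $Y_e+Y_f=1$, and discard the last sum in (7). What remains is $2cd\,Y_eY_f\le(Y_eM_e^f+Y_fM_f^e)^2$, which yields the known constant 2. The improvement thus comes from the dual parallel classes of Step 4.

## 4. The upper bounds

Let $M\in\mathcal M_q$. We may assume that $M_{ef}M^{ef}>0$, so $\{e,f\}$ is independent. Let $E$ consist of all elements other than $e$ and $f$.

If $q=\infty$, take $X=\{e,f\}$. If $q$ is finite, fix a representation and let $X$ consist of $e$, $f$ and $q-1$ new elements, one at each remaining point of the line through $e$ and $f$. In this case $p_*=0$, because every projective hyperplane meets the line.

In both cases,
$$s^2=M_{ef}M^{ef},\qquad g=p_*+\sum_{x\ne e,f}p_x,\qquad M_e^f=p_f+g,\qquad M_f^e=p_e+g.$$
Divide $g$, $p_*$ and all the $p_x$ by $s$, keeping the same names. Put
$$a=p_f+g,\qquad b=p_e+g,\qquad m=\sqrt{ab},\qquad t=m-g\ge0.$$
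Then (1) is the inequality $m^2\ge1/C$. Also put
$$\gamma=p_*+\sum_{x\ne e,f}\frac{p_x}{1+p_x},$$
and note that $0\le\gamma\le g$.

**Lemma 7.** $(1+t)(1+\gamma)\ge2$.

*Proof.* After clearing denominators, (2) reads
$$(1+\gamma)p_ep_f+\gamma(p_e+p_f)+\gamma\ge1. \tag{8}$$
Let $\delta=p_e+p_f-2t=a+b-2\sqrt{ab}\ge0$. The identity $(t+g)^2=(p_e+g)(p_f+g)$ gives $t^2-p_ep_f=g\delta$. So replacing both $p_e$ and $p_f$ by $t$ changes the left side of (8) by $\big((1+\gamma)g-\gamma\big)\delta\ge0$. Hence
$$0\le(1+\gamma)t^2+2\gamma t+\gamma-1=(1+t)\big((1+t)(1+\gamma)-2\big).\qquad∎$$

**Proof of the upper bound in Theorem 2.** If $q=\infty$, Lemma 7 gives
$$2+m=(1+t)+(1+g)\ge2\sqrt{(1+t)(1+\gamma)}\ge2\sqrt2,$$
so $m\ge2\theta$.

If $q$ is finite, put $k=q-1$. Concavity of $p\mapsto p/(1+p)$ gives
$$\gamma\le\frac{kg}{k+g}=k-\frac{k^2}{k+g}.$$
By Lemma 7 and the Cauchy–Schwarz inequality,
$$q\ge\frac2{1+t}+\frac{k^2}{k+g}\ge\frac{(\sqrt2+k)^2}{1+t+k+g}=\frac{(q+\theta)^2}{q+m}.$$
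Thus $m\ge2\theta+\theta^2/q$. ∎

**Proof of the upper bound in Theorem 3.** By (2) and concavity,
$$\frac1{1+p_e}\le p_*+\sum_{x\ne e}\frac{p_x}{1+p_x}\le\frac a{1+a/q}.$$
With $\eta=1-1/q$, this says that $ap_e\ge1-\eta a$. The hypothesis is $g\ge\eta a$. Therefore
$$ab=ap_e+ag\ge1-\eta\,a(1-a)\ge1-\frac\eta4=\frac{3q+1}{4q}.$$
If $f$ is free, then $p_f=0$, so the hypothesis holds with $q=\infty$. ∎

The following consequence will give Theorem 5.

**Lemma 8.** *Let $M$ be a binary matroid on $E\sqcup X$, where $X=\{e_1,e_2,e_3\}$ is a circuit. Let $Z_i$ be the total weight of the sets $S\subseteq E$ for which $S+e_i$ is a basis. Then $cd\le\max_{i<j}Z_iZ_j$.*

*Proof.* Assume that $cd>0$. Label the points so that $p_{e_3}$ is the largest of the three type weights, and use the notation above with $e=e_1$ and $f=e_2$. Then $g=p_{e_3}$ and $m\le2g$, so $t\le m/2$. Since $\gamma=g/(1+g)$, Lemma 7 becomes $t(1+2g)\ge1$. Hence
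$$1\le t+2tg\le\frac m2+\frac{m^2}2.$$
This forces $m\ge1$, that is, $cd\le Z_1Z_2$. ∎

## 5. Sharpness and the lower bounds

The lower bound $4/3$ is due to Divoux and Wang. We include that case because we need examples over every infinite field in which $f$ is free.

Fix a field $\mathbb F$ and integers $k\ge1$, $n\ge2$. Let $V=V_1+\dots+V_k$, where the spaces $V_i$ have dimension $n+1$, contain a common nonzero vector $e$, and satisfy
$$V/\langle e\rangle=\bigoplus_i V_i/\langle e\rangle.$$
Choose $f_i\in V_i\setminus\langle e\rangle$ and put $f=\sum_if_i$. Let $E=E_1\sqcup\dots\sqcup E_k$, with all weights equal to 1, where the sets $E_i$ are as follows.

- If $\mathbb F=\mathbb F_q$, then $E_i$ consists of all nonzero vectors of $V_i$.
- If $\mathbb F$ is infinite, put $q=\infty$. Choose $2n$ vectors $E_i$, and the vector $f_i$, so that $E_i\cup\{e,f_i\}$ is in general position in $V_i$ and $f$ lies in no hyperplane spanned by elements of $E+e$. Then $f$ is free.

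Take $X$ as in Section 4. Let $a_1$, $d_1$ and $c_1$ count the sets $S\subseteq E_i$ for which, respectively, $S+e$, $S$ and $S+e+f_i$ is a basis of $V_i$. Let $p_1$ count those for which $S+f_i$ is a basis of $V_i$ and $e\in\langle S\rangle$.

For finite $q$, counting ordered bases gives
$$\frac{d_1}{a_1}=\frac{q^{n+1}-1}{n+1},\qquad\frac{c_1}{a_1}=\frac n{q^{n+1}-q}.$$
Symmetry among the $q+1$ points of $\langle e,f_i\rangle$ gives $p_1/a_1=1/q$. For $q=\infty$, we have $d_1/a_1=c_1/a_1=n/(n+1)$ and $p_1=0$. In both cases $c_1d_1/a_1^2\to1$ as $n\to\infty$.

Now project a set $S\subseteq E$ to $V/\langle e\rangle$. Its nullity and corank there are sums over the $k$ summands. The sets counted by $M_e^f$, $d$, $c$ and $p_e$ have (nullity, corank) equal to $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$, respectively. Choosing the summands that carry the nullity and the corank gives
$$M_e^f=a_1^k,\qquad d=kd_1a_1^{k-1},\qquad c=kc_1a_1^{k-1},$$
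$$p_e=kp_1a_1^{k-1}+k(k-1)c_1d_1a_1^{k-2}.$$

For $q=\infty$, we have $p_f=0$ and $p_*=a_1^k$. For finite $q$ and $\tau\in\mathbb F_q$, take an automorphism of $V_1$ that fixes $e$ and sends $f_1$ to $f_1+\tau e$, and extend it by the identity on the other $V_i$. These maps preserve $E$ and act transitively on $X-e$. So $p_x=a_1^k/q$ for every $x\ne e$. In both cases $g=(1-1/q)M_e^f$.

Divide all quantities by $a_1^k$ and let $n\to\infty$. Then $s\to k$ and $p_e\to k(k-1+1/q)$. The left side of (2) tends to
$$\frac{k-1+1/q}{k+1/q}+\frac1{k+1/q}=1.$$
Thus Theorem 1 is asymptotically tight for every $k$ and every field.

For $k=2$ we obtain
$$\frac{M_{ef}M^{ef}}{M_e^fM_f^e}\longrightarrow\frac4{3+1/q}.$$
This proves the lower bound in Theorem 2 and the optimality statements in Theorem 3. Finally, for every infinite field $\mathbb F$,
$$\alpha(\mathbb F_2)\le C_2<\tfrac65\le\alpha(\mathbb F_3)\le C_3<\tfrac43\le\alpha(\mathbb F).$$
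This completes the proofs of Theorems 2 and 3. ∎

## 6. Forests and the random-cluster model

For a matroid on $E\sqcup X$, a weight function $\chi$, and $T\subseteq X$, put
$$Z_T=\sum_{S\subseteq E}w(S)\chi(S\cup T).$$
Consider the following two statements.

**(P)** If $M\in\mathcal M_q$ and $X=\{e,f\}$, then $Z_\varnothing Z_{ef}\le C_qZ_eZ_f$.

**(T)** If $M$ is binary and $X=\{e_1,e_2,e_3\}$ is a circuit, then $Z_\varnothing Z_{e_1e_2}\le\max_{i<j}Z_{e_i}Z_{e_j}$.

Both hold when $\chi$ is the indicator of the bases, by Theorem 2 and Lemma 8. Both inequalities are preserved by a common rescaling of the $Z_T$ and by limits. We transfer them to the other three models in turn.

We use an extension of $M$ of rank $r+n$, whose new elements are added to $E$.

- For finite $q$, embed a representation of $M$ in $\mathbb F_q^{r+n}$ and add every vector of this space.
- For $q=\infty$, add $n$ coloops, then add $N\ge r+n$ elements freely, and then delete the $n$ auxiliary elements.

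In both cases the extension lies in $\mathcal M_q$, and its restriction to the original ground set is $M$. Products of factors $1-q^{-i}$ are read as 1 when $q=\infty$.

**From bases to independent sets.** For finite $q$, give each new element the weight $n/q^{r+n}$. For $q=\infty$, use the weight $n/N$ and let $N\to\infty$.

A dependent set of $M$ extends to no basis. For an independent set of size $r-l$, the total weight of its completions to a basis by new elements is
$$\frac{n^{n+l}}{(n+l)!}\prod_{i=1}^{n+l}(1-q^{-i}).$$
After division by $n^n/n!$, this tends as $n\to\infty$ to a positive constant that does not depend on $l$. So (P) and (T) hold for independent sets.

**From independent sets to spanning sets.** The spanning sets of a matroid are the complements of the independent sets of its dual. Thus (P) follows by passing to $M^*$ and inverting the weights.

For (T), we may assume that $E$ spans $M$, since otherwise $Z_\varnothing=0$. Then $Z_\varnothing$, $Z_{e_i}$ and $Z_{e_1e_2}$ are the weighted counts of spanning sets of $M|E$, $(M/e_i)|E$ and $M/X$. The row spaces of these five binary matroids are a subspace $L\subseteq\mathbb F_2^E$, a subspace $L_0\subset L$ of codimension two, and the three subspaces strictly between them.

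Conversely, every pair $L_0\subset L$ of codimension two arises in this way. Indeed, represent $E$ by the coordinate functionals on $L$, and let $X$ consist of the three nonzero functionals that vanish on $L_0$.

Apply (T) for independent sets to the pair $L^\perp\subset L_0^\perp$, with inverted weights. This replaces the five matroids by their duals, so it gives (T) for spanning sets.

**From spanning sets to the random-cluster model.** The case $\lambda=1$ is trivial, so let $0<\lambda<1$. Choose a subset $J$ of the new elements with probability proportional to its weight.

For finite $q$, give each new element the weight $\exp(\lambda n/q^{r+n})-1$. Then $J$ is distributed as the set of values of a Poisson$(\lambda n)$ number of independent uniform vectors. For $q=\infty$, use the weight $\lambda n/N$ and let $N\to\infty$, so that $|J|$ becomes Poisson$(\lambda n)$.

If $S$ has rank $r-l$ in $M$, then $S\cup J$ spans the extension with probability
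$$\sum_{k\ge0}\exp(-\lambda n)\frac{(\lambda n)^{n+l+k}}{(n+l+k)!}\prod_{i=k+1}^{n+l+k}(1-q^{-i}).$$
Divide by $\exp(-\lambda n)(\lambda n)^n/n!$. The $k$th term is then at most $\lambda^{l+k}$. By dominated convergence, the sum tends to
$$\lambda^l\sum_{k\ge0}\lambda^k\prod_{i>k}(1-q^{-i}),$$
which is $\lambda^l$ times a positive constant. So (P) and (T) hold for the random-cluster weight.

**Proof of Theorem 4.** The first assertion is (P). The others follow because graphic matroids are binary and $C_2<1.1965$. ∎

For uniform connected spanning subgraphs, inserting (P) into [13, Lemma 2.1] improves the constant $10/9$ obtained there to $1+(C_2-1)/(C_2+1)^2<1.041$.

**Proof of Theorem 5.** Let $E$ be the set of edges other than $e$ and $f$. Put $e_1=e$ and $e_2=f$, and add a new edge $e_3=v_1v_2$. Then $X=\{e_1,e_2,e_3\}$ is a circuit.

Let $D_i$ be the event that the ends of $e_i$ are connected to each other but not to the third of the vertices $v_0,v_1,v_2$. The hypothesis says that $\mu(D_3)\ge\mu(D_1)$ and $\mu(D_3)\ge\mu(D_2)$.

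Let $W_i$ be the sum of $w(S)\chi(S)$ over the sets $S\subseteq E$ in $D_i$. Every configuration in $D_3$ avoids $e$ and $f$. Restricting to subsets of $E$ therefore preserves the weight of $D_3$, and can only decrease the weights of $D_1$ and $D_2$. Hence $W_3\ge W_1$ and $W_3\ge W_2$.

For $i=1,2$, we have
$$Z_{e_i}-Z_{e_3}=\begin{cases}W_3-W_i&\text{for forests},\\(\lambda^{-1}-1)(W_3-W_i)&\text{for the random-cluster model}.\end{cases}$$
So $Z_{e_3}$ is the smallest of the three numbers $Z_{e_i}$. Now (T) gives $Z_\varnothing Z_{ef}\le Z_eZ_f$, which is the asserted negative correlation. ∎

## 7. The remaining gap

The numbers $p_e=p_f=p_*=\theta s$ satisfy (2) with equality and give the ratio $C_\infty$. So no better general constant follows from (2) for $X=\{e,f\}$ alone. We do not know whether matroids can approach these values. In view of Theorem 3, we conjecture that
$$\alpha(\mathbb F_q)=\frac{4q}{3q+1}\qquad\text{and}\qquad\alpha_{\rm Mat}=\frac43.$$
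For $q=2$ this is the conjecture of Huh, Schröter and Wang.

## References

1. P. Brändén and J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020), 821–891.
2. Y.-B. Choe and D. G. Wagner, *Rayleigh matroids*, Combin. Probab. Comput. 15 (2006), 765–781.
3. R. A. Çiçeksiz and M. Ravichandran, *Negative correlations for forests and the $q<1$ random cluster model*, arXiv:2610.00549.
4. T. Feder and M. Mihail, *Balanced matroids*, Proc. 24th ACM Symposium on Theory of Computing (1992), 26–38.
5. H. Garland, *$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups*, Ann. of Math. 97 (1973), 375–423.
6. G. R. Grimmett and S. N. Winkler, *Negative association in uniform forests and connected graphs*, Random Structures Algorithms 24 (2004), 444–460.
7. A. Gupta, *Edges of the uniform random forest of $K_n$ are pairwise negatively correlated for every $n$*, arXiv:2609.26134.
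8. B. Helffer and J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994), 349–409.
9. J. Huh, B. Schröter and B. Wang, *Correlation bounds for fields and matroids*, J. Eur. Math. Soc. 24 (2022), 1335–1351.
10. J. Kahn, *A normal law for matchings*, Combinatorica 20 (2000), 339–391.
11. P. D. Seymour and D. J. A. Welsh, *Combinatorial applications of an inequality from statistical mechanics*, Math. Proc. Cambridge Philos. Soc. 77 (1975), 485–495.
12. Y. Shenfeld and R. van Handel, *Mixed volumes and the Bochner method*, Proc. Amer. Math. Soc. 147 (2019), 5385–5402.
13. P. Tang and Z. Zhang, *Pairwise correlation bounds for the random-cluster model with cluster weight at most one*, arXiv:2611.11993.
14. *Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model*, arXiv:2611.05228.
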